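\documentclass[12pt]{article}
\usepackage{amssymb, amsmath, amsthm}

\newcommand{\mr}[1]{\mathrm{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mb}[1]{\mathbf{#1}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\F}{{\bf F}}
\newcommand{\zp}{{\bf Z}_p}
\newcommand{\qp}{{\bf Q}_p}
\newcommand{\fp}{{\bf F}_p}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\ind}{ind}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Cup products, $p$-adic double zeta values,\\ and real cyclotomic class groups}
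\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For primes $p \ge 5$, we give a $p$-adic analytic formula for the Fitting ideals of the even eigenspaces of the unramified Iwasawa module over $\Q(\mu_{p^\infty})$. We show that certain explicit $p$-adic double zeta values vary meromorphically in the weight, with poles only at zeros of the Kubota-Leopoldt function. The Fitting ideal is generated by that function and the numerators of the normalized principal parts, which we identify with images of cup products of cyclotomic units. This yields a formula for the $p$-part of the real class number that involves neither units nor auxiliary primes, and analytic criteria for the conjectures of Kummer-Vandiver and Greenberg.
\end{abstract}

\section{Introduction}

\subsection{Background}

Let $p \ge 5$ be a prime, let $A$ be the $p$-part of the class group of $F = \Q(\mu_p)$, and let $X$ be the Galois group of the maximal unramified abelian pro-$p$ extension of $K = \Q(\mu_{p^\infty})$. These split into eigenspaces $A^{(i)}$ and $X^{(i)}$ for the powers $\omega^i$ of the Teichm\"uller character. For odd $i$, their sizes can be read off from zeta values, by the theorems of Herbrand, Ribet, and Mazur-Wiles \cite{mw}. Sharifi \cite{sh} proposed a description of their elements: cup products of cyclotomic units should correspond to values of a two-variable $p$-adic $L$-function modulo an Eisenstein ideal. Fukaya and Kato \cite{fk} proved a form of this conjecture in which both sides are multiplied by the derivative of the $p$-adic zeta function. See \cite{ohta} and \cite{sh-lens} for later developments.

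The even eigenspaces have remained outside this picture. The Kummer-Vandiver conjecture predicts that they vanish, and Greenberg's conjecture predicts that $X^{(i)}$ is finite for even $i$. The $p$-adic class number formula does not compute them, since it contains the regulator of the full unit group. Other descriptions use auxiliary primes, through reductions of cyclotomic units \cite{ks} or through Gauss sums \cite{ichimura}, or else they use ring-theoretic properties of Hecke algebras \cite{wake}.

We show here that the even eigenspaces are governed by \emph{double} zeta values. The mechanism is as follows. For odd $a, b \ge 3$, there is a unique mixed Tate motive over $\Z$ obtained by splicing the extensions with periods $\zeta(a)$ and $\zeta(b)$. It has a $p$-adic period $Z(a,b)$. The obstruction to a Galois-stable lattice with the standard graded pieces is one of the cup products of \cite{sh}. The obstruction to such a lattice stable only under the decomposition group at $p$ is, for small $a+b$, the denominator of $Z(a,b)$. An obstruction that is nonzero globally and zero locally produces an unramified extension of the real subfield of $F$. Since the cup products generate the group in which they lie, all such extensions are detected in this way.

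We do not prove the conjectures of Kummer-Vandiver or Greenberg. We prove that they are equivalent to statements about explicit $p$-adic numbers.

\subsection{A special case} \label{special}

Take $p = 691$, which divides the Bernoulli number $B_{12}$, and set
$$
H_s = \sum_{0<m<n<691} \frac{(-1)^n}{m^{12-s}n^s}.
$$
Our results show that $A^{(12)} = 0$ if and only if
\begin{equation} \label{example}
4H_3 + 331H_5 + 486H_7 + 53H_9 - 3H_{11} \not\equiv 0 \bmod 691.
\end{equation}
Moreover, $691\cdot(Z(3,9),Z(5,7),Z(7,5),Z(9,3))$ is congruent to a multiple of $(1,-3,3,-1)$, and this multiple is nonzero exactly when \eqref{example} holds. The latter vector consists of the inner coefficients of the even period polynomial of Ramanujan's cusp form. The occurrence of this polynomial and of $691$ in depth two was found by Ihara and Takao \cite{ihara} and by Gangl, Kaneko, and Zagier \cite{gkz}. What is new is its bearing on the real class group.

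\subsection{Summary of the results}

For $n \ge 2$, let $\zeta_p(n) = L_p(n,\omega^{1-n})$, which vanishes for even $n$. Set $\epsilon_n = 2^{1-n}-1$ for $n \ne 1$ and $\epsilon_1 = 1$. For $r, s \ge 1$, define
$$
H(r,s) = \frac{1}{2}\lim_{j \to \infty} \sum_{\substack{0<m<n<p^j \\ p \nmid mn}} \frac{(-1)^n}{m^r n^s} \in \zp.
$$
Let $k \ge 4$ be even. For odd $a \ge 3$ and odd $s$ with $3 \le s \le k-1$, put $r = k-s$ and
$$
M_{s,a} = \epsilon_{k-a}\left(\epsilon_a\binom{a-1}{s-1} - \binom{a-1}{r-1} + \delta_{a,r}\right).
$$
The square matrix $M$ formed by the entries with $a \le k-1$ is invertible over $\Q$. Indeed, after column $a$ is multiplied by $2^{a-1}/\epsilon_{k-a}$, it is integral and unitriangular modulo $2$. We define $Z(a,k-a) \in \qp$, for odd $a$ with $3 \le a \le k-1$, by the equations
\begin{equation} \label{system}
\sum_{\substack{3 \le a < k \\ a \text{ odd}}} M_{s,a}Z(a,k-a) = H(k-s,s) + \sum_{\substack{a > k \\ a \text{ odd}}} M_{s,a}\,p^{a-k}\zeta(k-a)\zeta_p(a).
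\end{equation}
The series converges, since $\epsilon_n\zeta(n) \in \Z[\frac12]$ for $n < 0$ and $v_p(\zeta_p(a)) \ge -1-v_p(a-1)$.

Fix an even $i$ with $2 \le i \le p-3$. Let $\Lambda = \zp[[T]]$, where $1+T$ acts as the element of $\Gal(K/\Q)$ with cyclotomic character $1+p$, and set $t_k = (1+p)^k-1$. By \cite{fw}, the power series with value $L_p(1-k,\omega^i)$ at each $t_k$ is a unit multiple of a distinguished polynomial $g$. Let $\mc{H}$ be the ring of analytic functions on the open unit disc over $\qp$, and set
$$
\mf{l}_a = \prod_{j=1}^{a}\left(\frac{\log(1+T)}{\log(1+p)} - j\right) \in \mc{H}.
$$
The zeros of $\mf{l}_a$ are the points $\nu(1+p)^j-1$ with $\nu \in \mu_{p^\infty}$ and $1 \le j \le a$. At these, $g$ is a nonzero multiple of a nonzero generalized Bernoulli number, so $g$ and $\mf{l}_a$ have no common zero.

\begin{theorem} \label{main}
Let $a$ run over the odd integers with $3 \le a \le i-3$.
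\begin{enumerate}
\item[a.] There is a unique $\mc{Z}_a \in g^{-1}\mc{H}$ such that, for all $k \ge i$ with $k \equiv i \bmod p-1$ and $b = k-a$,
$$
\mc{Z}_a(t_k) = \frac{1-p^{b-1}}{1-p^{k-1}}\left(Z(a,b) + \frac{p^a}{1-p^a}\zeta_p(a)\zeta_p(b)\right).
$$
\item[b.] Let $h_a$ be the polynomial of degree less than $\deg g$ such that $\mc{Z}_a/\mf{l}_a - h_a/g$ is regular at the zeros of $g$. Then $h_a \in \zp[T]$, and
$$
\Fitt_{\Lambda} X^{(i)} = (g, h_3, h_5, \ldots, h_{i-3}).
$$
\end{enumerate}
\end{theorem}

We have $A^{(i)} = X^{(i)}/TX^{(i)}$, and the characteristic ideal is the smallest principal ideal containing the Fitting ideal. The following is therefore immediate.

\begin{corollary} \label{greenberg}
The order of $A^{(i)}$ is the largest power of $p$ dividing $g(0)$ and all $h_a(0)$. The characteristic polynomial of $X^{(i)}$ is $g/d$, where $d$ is the monic polynomial of least degree such that all $d\mc{Z}_a$ lie in $\mc{H}$. In particular, $X^{(i)}$ is finite if and only if each zero of $g$ is a pole of the same order of some $\mc{Z}_a$.
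\end{corollary}

The vanishing of $A^{(i)}$ can be tested in a single weight.

\begin{theorem} \label{vandiver}
For even $k$ with $2 \le k \le p-3$, the order of $X^{(k)}/(T-t_k)X^{(k)}$ is the largest power of $p$ dividing $B_k$ and all $B_kZ(a,k-a)$ with $a$ odd and $3 \le a \le k-3$. These numbers lie in $\zp$, and $A^{(k)} \neq 0$ if and only if $p$ divides all of them.
\end{theorem}

\begin{corollary} \label{elementary}
Let $k$ be as in Theorem \ref{vandiver}. Suppose that $v_p(B_k) = 1$ and $p \nmid 2^{k-1}-1$. If the vector with entries
$$
H_s = \sum_{0<m<n<p} \frac{(-1)^n}{m^{k-s}n^s} \qquad (s = 3, 5, \ldots, k-1)
$$
is not in the column span of $M$ modulo $p$, then $A^{(k)} = 0$. The converse holds if $p^2 \nmid \det M$.
\end{corollary}

In Section \ref{galois}, we express the Fitting ideal through the restrictions to inertia of global classes. This step is in the spirit of \cite{ichimura}, with cup products in place of Gauss sums. It requires a generation statement of the kind conjectured in \cite{mcs} and \cite{sh-cup}. We know of no published proof of it that is free of hypotheses, so we give one in Section \ref{products}. In Section \ref{periods}, we identify $Z(a,b)$ as a period. The $2$-adic argument for the invertibility of $M$ is Deligne's \cite{de-mu}, and formulas for $p$-adic double zeta values of the type we use are found in work of \"Unver \cite{unver}, of Furusho, Komori, Matsumoto, and Tsumura \cite{fkmt}, and of Jarossay \cite{jarossay}. The theorems are proved in Section \ref{comparison}.

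\section{Galois cohomology} \label{galois}

\subsection{Iwasawa modules}

Let $G_S$ be the Galois group of the maximal extension of $\Q$ unramified outside $p$ and $\infty$. All cohomology is continuous. Let $\mf{X}$ be the Galois group of the maximal abelian pro-$p$ extension of $K$ unramified outside $p$. We use the following facts from \cite{mw} and \cite[Chapters 13 and 15]{wa-book}.

The $\Lambda$-module $\mf{X}^{(i)}$ is finitely generated and torsion, has no nonzero finite submodule, and has characteristic ideal $(g)$. It is therefore the cokernel of a square matrix $B$ of determinant $g$. The $\omega^i$-eigenspace of the Galois group of the maximal abelian pro-$p$ extension of $\qp(\mu_{p^\infty})$ is free of rank one over $\Lambda$. We fix a generator $\tau$, to be normalized in Section \ref{interpolation}. Then $X^{(i)} = \mf{X}^{(i)}/\Lambda\tau$.

For a finitely generated $\Lambda$-module $N$, let $N^\sharp$ denote $N$ with the action of $\Gal(K/\Q)$ in which $\Gal(K/F)$ acts through $\Lambda$ and the torsion subgroup acts through $\omega^i$. Thus $(\Lambda/(T-t_k))^\sharp = \zp(k)$ for $k \equiv i \bmod p-1$. As $\omega^i \neq 1$, inflation-restriction gives
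\begin{equation} \label{infres}
H^1(G_S,N^\sharp) = \Hom_\Lambda(\mf{X}^{(i)},N), \qquad H^1(\qp,N^\sharp) \cong N,
\end{equation}
the second map being evaluation at $\tau$. In particular, $H^1(G_S,\Lambda^\sharp) = 0$, and $H^1(G_S,\zp(k)) = 0$ for positive $k \equiv i \bmod p-1$. By local duality, $H^2(\qp,\Lambda^\sharp) = 0$. Let $\mb{e} \in H^1(\qp,\Lambda^\sharp)$ be the class with value $1$ at $\tau$, and set $Y = H^2(G_S,\Lambda^\sharp)$.

\begin{proposition} \label{fitting}
The connecting map for multiplication by $g$ on $\Lambda^\sharp$ is an isomorphism $\Hom_\Lambda(\mf{X}^{(i)},\Lambda/g) \to Y$. If $\ell \colon Y \to \Lambda/g$ denotes its inverse followed by evaluation at $\tau$, then $\Fitt_\Lambda X^{(i)}$ is the inverse image of $\ell(Y)$ in $\Lambda$.
\end{proposition}

\begin{proof}
As $G_S$ has $p$-cohomological dimension $2$, we have $Y/(T-t_i)Y = H^2(G_S,\zp(i))$. This is finite by the Euler characteristic formula, so $Y$ is torsion. For any nonzero $h \in \Lambda$, the connecting map identifies $\Hom_\Lambda(\mf{X}^{(i)},\Lambda/h)$ with $Y[h]$. Hence $g$ kills $Y$, and the first statement follows on taking $h = g$.

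A homomorphism $\mf{X}^{(i)} \to \Lambda/g$ is given by a row vector $x$ such that $xB = gy$ for some $y$, that is, such that $x = y\,\mr{adj}(B)$. If the column vector $v$ represents $\tau$, then $\ell(Y)$ is thus generated by the entries of $\mr{adj}(B)v$. Together with $g$, these are up to sign the maximal minors of the presentation matrix $(B \mid v)$ of $X^{(i)}$.
\end{proof}

\subsection{Cup products and their local components}

Fix a compatible system of roots of unity $\zeta_{p^j}$. For odd $n \ge 3$, let $c_n \in H^1(G_S,\zp(n))$ be the Deligne-Soul\'e element, the limit of the corestrictions of $(1-\zeta_{p^j}) \otimes \zeta_{p^j}^{\otimes(n-1)}$. Set
$$
x_n = \frac{c_n}{(n-1)!\,(1-p^{n-1})} \in H^1(G_S,\qp(n)).
$$

Let $a$ be odd with $3 \le a \le i-3$. By Shapiro's lemma, the norm compatible sequence $(1-\zeta_{p^j})$ gives a class $\mb{c}_a \in H^1(G_S,\Lambda^\sharp(-a))$ whose specialization at $t_k$ is $c_{k-a}$. As $a < p$, the class $x_a$ is a unit multiple of $c_a$. Let $E_a$ be the corresponding extension of $\zp$ by $\zp(a)$. Tensoring with $\Lambda^\sharp(-a)$, we obtain an exact sequence
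$$
0 \to \Lambda^\sharp \to \mb{E}_a \to \Lambda^\sharp(-a) \to 0.
$$
We also write $\mb{e}$ for the image of $\mb{e}$ in $H^1(\qp,\mb{E}_a)$.

\begin{proposition} \label{lifts}
There exist a lift $\mb{z}_a \in H^1(G_S,\mb{E}_a)$ of $g\mb{c}_a$, a lift $\mb{w}_a \in H^1(\qp,\mb{E}_a)$ of the local component $\loc\mb{c}_a$, and $h'_a \in \zp[T]$ of degree less than $\deg g$ such that
\begin{equation} \label{localglobal}
\loc\mb{z}_a = g\mb{w}_a + h'_a\mb{e}.
\end{equation}
Moreover, $h'_a \equiv \pm\ell(x_a \cup \mb{c}_a) \bmod g$.
\end{proposition}

\begin{proof}
Lift a cocycle for $\mb{c}_a$ to a cochain $\tilde c$ with values in $\mb{E}_a$. Then $y = d\tilde c$ takes values in $\Lambda^\sharp$ and represents $\pm x_a \cup \mb{c}_a$. There are $\Lambda^\sharp$-valued cochains $f$ on $G_S$ and $f'$ on the decomposition group with $df = gy$ and $df' = \loc y$. Take $\mb{z}_a$ and $\mb{w}_a$ to be the classes of $g\tilde c - f$ and $\tilde c - f'$. Then $\loc\mb{z}_a - g\mb{w}_a$ is the class of $gf'-f$. Modulo $g$, the cochain $f$ is a cocycle that the connecting map takes to $y$. This proves \eqref{localglobal} and the congruence for some $h'_a \in \Lambda$. We reduce its degree by Weierstrass division, changing $\mb{w}_a$ by a multiple of $\mb{e}$.
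\end{proof}

\section{Products of cyclotomic elements} \label{products}

\subsection{Symbols}

\begin{theorem} \label{generation}
For even $k$ with $2 \le k \le p-3$, the group $H^2(G_S,\fp(k))$ is spanned by the images of the $c_a \cup c_{k-a}$ with $a$ odd and $3 \le a \le k-3$.
\end{theorem}

By Nakayama's lemma, the classes $x_a \cup \mb{c}_a$ then generate $Y$. Propositions \ref{fitting} and \ref{lifts} yield the following.

\begin{corollary} \label{fitt2}
We have $\Fitt_\Lambda X^{(i)} = (g,h'_3,h'_5,\ldots,h'_{i-3})$.
\end{corollary}

The rest of this section proves Theorem \ref{generation}. For $k \le 4$, the group is zero by Proposition \ref{fitting}, as $p \nmid B_k$. So, we assume that $k \ge 6$.

All $K$-groups below are tensored with $\zp$, and $\Tr$ denotes the transfer. Write $\zeta$ for our primitive $p$th root of unity, and let $\sigma_j \in \Gal(F/\Q)$ take $\zeta$ to $\zeta^j$. Set $\mc{K} = K_2(\Z[\zeta,\frac1p])$. The tame symbols, normalized by $\partial_v\{x,y\} = \bar y^{v(x)}$ for a unit $y$, give an exact sequence
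$$
0 \to \mc{K} \to K_2(F) \xrightarrow{\partial} \bigoplus_{v \nmid p} \kappa(v)^\times \otimes \zp \to 0.
$$
For multiplication by $p$, the snake lemma provides a Galois equivariant map
$$
\beta \colon \bigoplus_{v \nmid p} \mu_p(\kappa(v)) \to \mc{K}/p, \qquad \beta(\partial z) = pz.
$$
Since $F$ has one prime over $p$, Tate's theorem \cite[Theorem 6.2]{tate} says that $\beta$ induces an isomorphism $A \otimes \mu_p \to \mc{K}/p$. Also, $\mc{K}/p$ is identified with $H^2_{\text{\'et}}(\Z[\zeta,\frac1p],\mu_p^{\otimes 2})$ in such a way that symbols of $p$-units become cup products (see \cite{tate} and \cite{mcs}).

A linear form on $H^2(G_S,\fp(k))$ is thus the same as a homomorphism $\lambda \colon \mc{K} \to \fp$ with $\lambda \circ \sigma_j = j^{2-k}\lambda$. \emph{We fix a $\lambda$ that kills the products in the theorem}, and we will show that $\lambda = 0$.

Put $\upsilon(w) = (1-w)(1-w^{-1})$. For $u, v \in \fp$, let $[u,v] = \{\upsilon(\zeta^u),\upsilon(\zeta^v)\}$ if $uv \neq 0$, and let $[u,v] = 0$ otherwise. Modulo $p$, the restriction of $c_a$ to $F$ is the Kummer class of $\prod_u(1-\zeta^u)^{u^{a-1}}$, tensored with $\zeta^{\otimes(a-1)}$. Our hypothesis therefore says that
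$$
\Phi(P) = \sum_{u,v \in \fp} P(u,v)\lambda([u,v])
$$
vanishes for $P = u^{a-1}v^{k-a-1}$ with $a$ odd and $3 \le a \le k-3$. It vanishes for even $a$ as well, since $[-u,v] = [u,v]$. By antisymmetry, there is then a constant $C$ such that
\begin{equation} \label{boundary}
\Phi(P) = C\,(P(0,1)-P(1,0))
\end{equation}
for every homogeneous $P \in \fp[u,v]$ of degree $k-2$.

\subsection{Lowering the level}

Let $Q \ge 1$ be prime to $p$, and let $t \in \Z$ be prime to $Q$. For $u, v \in \fp^\times$, set
$$
S_{Q,t}(u,v) = \sum_{\alpha}\Tr_{F(\alpha)/F}\{\upsilon(\zeta^u\alpha),\upsilon(\zeta^v\alpha^t)\} \in \mc{K},
$$
where $\alpha$ runs over the closed points of $\mu_Q$ over $F$. Choose $m_0, \ldots, m_n \in \Z^2$ with $m_0 = (1,0)$ and $m_n = (t,-Q)$ such that consecutive vectors form bases of $\Z^2$. For $m = (c,d) \in \Z^2$, set
$$
\nu(m) = -Quc + (v-tu)d \in \fp.
$$
The next lemma is an analogue for $K_2$ of the reciprocity law for Dedekind sums. Compare the cocycle of Sharifi and Venkatesh \cite{sv}.

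\begin{lemma} \label{descent}
We have $S_{Q,t}(u,v) = \sum_{j=1}^n [\nu(m_{j-1}),\nu(m_j)]$.
\end{lemma}

\begin{proof}
Let $z$ be the coordinate on ${\bf G}_m$ over $F$. Set $w = \zeta^u z$ and $w_m = z^{Qc}(\zeta^v z^t)^d$. At the point $w = 1$, we have $w_m = \zeta^{\nu(m)}$. If $(m,m')$ is a basis of $\Z^2$, then $w_m$ and $w_{m'}$ are nowhere both equal to $1$, since $z^Q = \zeta^v z^t = 1$ has no solution. Call a primitive vector $m$ good if $\nu(m) \neq 0$. For good $m$, choose a basis $(m,m')$, and set
$$
R(m) = \sum_{w_m(x) = 1}\Tr_{F(x)/F}\{\upsilon(w(x)),\upsilon(w_{m'}(x))\} \in K_2(F),
$$
the sum being over closed points of ${\bf G}_m$. This does not depend on $m'$ or on the sign of $m$. The vectors $m_0$ and $m_n$ are good, as $\nu(m_0) = -Qu$ and $\nu(m_n) = -Qv$. We have $R(m_0) = S_{Q,t}(u,v)$. We also have $R(m_n) = 0$, since $w_{m_n}$ is a constant other than $1$.

Suppose that $(m,m')$ is a basis of good vectors. By Weil reciprocity \cite{bt}, the transfers of the residues of
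$$
\{\upsilon(w_m),\upsilon(w),\upsilon(w_{m'})\} \in K_3^M(F(z))
$$
sum to zero. On ${\bf G}_m$, the three entries have disjoint double zeros and no poles. At $0$ and $\infty$, each nonconstant entry has leading coefficient in $-\mu_p$, and at most one entry is constant, of the form $\upsilon(\zeta^c)$. The residues at these two points vanish, since $\{\zeta,\zeta\}$ and $\{1-\zeta^c,\zeta\}$ do. We obtain
$$
R(m) - R(m') = [\nu(m),\nu(m')].
$$
Finally, suppose that $m_j$ is not good. Its neighbors are then good, and $m_{j+1} = \pm m_{j-1} + cm_j$ for some $c \in \Z$. Adding $\pm m_j$ repeatedly, we join $\pm m_{j-1}$ to $m_{j+1}$ by a chain of good vectors on which $\nu$ is constant. Hence $R(m_{j-1}) = R(m_{j+1})$, while the two terms of the formula that involve $m_j$ are zero. The result follows by summation.
\end{proof}

For a root of unity $\alpha$ of order prime to $p$, set $\eta_a(\alpha) = \prod_{u=1}^{p-1}\upsilon(\zeta^u\alpha)^{u^{a-1}}$.

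\begin{proposition} \label{vanishing}
If $\alpha$ and $\alpha'$ are roots of unity of the same order $Q$ prime to $p$, then
$$
\lambda\bigl(\Tr_{F(\mu_Q)/F}\{\eta_3(\alpha),\eta_{k-3}(\alpha')\}\bigr) = 0.
$$
\end{proposition}

\begin{proof}
Write $\alpha' = \alpha^t$, and let $P = u^2v^{k-4}$. The map $(u,v) \mapsto (\nu(m_{j-1}),\nu(m_j))$ is a linear automorphism of $\fp^2$. Let $P_j$ be $P$ expressed in these coordinates. Since $uv$ divides $P$, Lemma \ref{descent} and \eqref{boundary} give
$$
\sum_{u,v \in \fp^\times} P(u,v)\lambda(S_{Q,t}(u,v)) = C\sum_{j=1}^n (P_j(0,1)-P_j(1,0)).
$$
Up to sign, there is a unique point $y_j \in \fp^2$ at which $\nu(m_j) = 0$ and $\nu(m') = \pm1$ for one, hence every, basis $(m_j,m')$. We have $P_j(0,1) = P(y_{j-1})$ and $P_j(1,0) = P(y_j)$. The right-hand side is therefore $C(P(y_0)-P(y_n))$, which is zero because $u = 0$ at $y_0$ and $v = 0$ at $y_n$. The same holds with $Q$ replaced by any of its divisors, and M\"obius inversion isolates the primitive $Q$th roots of unity.
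\end{proof}

\subsection{Ideal classes as transfers of symbols}

Let $N > 1$ be a power of $3$, let $F_N = F(\mu_N)$, and let $\mc{E}$ be the unit group of $F_N$. Let $q \equiv 1 \bmod Np$ be a prime, and fix a generator $\rho$ of $\mu_p(\F_q)$. For a prime $\mf{q}$ of $F_N$ over $q$, define $\ind_{\mf{q}} \colon \mc{E} \to \fp$ by
$$
y^{(q-1)/p} \equiv \rho^{\ind_{\mf{q}}(y)} \bmod \mf{q}.
$$
Let $\lambda_{\mf{q}}$ be the value of $\lambda \circ \beta$ on $\rho$, placed at the prime $\mf{q} \cap F$. The following argument uses the derivative construction of Thaine \cite{thaine} and Kolyvagin.

\begin{lemma} \label{classes}
For any primitive $N$th roots of unity $\theta$ and $\theta'$, we have
$$
\sum_{\mf{q} \mid q} \ind_{\mf{q}}(\eta_3(\theta))\,\ind_{\mf{q}}(\eta_{k-3}(\theta'))\,\lambda_{\mf{q}} = 0.
$$
\end{lemma}

\begin{proof}
Let $L' = F_N(\mu_q)$, and let $L$ be its subfield of degree $p$ over $F_N$. Let $\pi$ be a uniformizer at $q$ of the degree $p$ subfield of $\Q(\mu_q)$. It is a uniformizer at each prime of $L$ over $q$. Choose a generator $\sigma$ of $\Gal(L/F_N)$ such that $\sigma\pi/\pi$ reduces to $\rho$. For a primitive $q$th root of unity $\zeta_q$, consider the units
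$$
y = N_{L'/L}\,\eta_3(\theta\zeta_q), \qquad y' = N_{L'/L}\,\eta_{k-3}(\theta'\zeta_q), \qquad x = \prod_{j=1}^{p-1}\sigma^j(y)^j.
$$
The projection formula and Proposition \ref{vanishing} show that $\lambda(\Tr_{L/F}\{x,y'\}) = 0$.

As $q \equiv 1 \bmod Np$, both $y$ and $y'$ have norm $1$ to $F_N$. Write $y = \sigma w/w$ with $w \in L^\times$. Since $\sigma x/x = y^p$, the element $x/w^p$ lies in $F_N$. Another use of the projection formula gives
$$
\Tr_{L/F_N}\{x,y'\} = p\Tr_{L/F_N}\{w,y'\}.
$$

We compute the tame symbols of $\Tr_{L/F_N}\{w,y'\}$. The ideal $(w)$ is fixed by $\sigma$. So, at a prime not dividing $pq$, the tame symbol is a power of the norm of $y'$, and it is trivial. Let $\mf{Q}$ be the prime of $L$ over a prime $\mf{q} \mid q$. Modulo $\mf{Q}$, we have $\zeta_q \equiv 1$, so $y \equiv \eta_3(\theta)^{(q-1)/p}$, and similarly for $y'$. We also have $y \equiv \rho^{v_{\mf{Q}}(w)}$, whence $v_{\mf{Q}}(w) \equiv \ind_{\mf{q}}(\eta_3(\theta)) \bmod p$. The tame symbol at $\mf{q}$ is therefore $\rho$ raised to the power $\ind_{\mf{q}}(\eta_3(\theta))\ind_{\mf{q}}(\eta_{k-3}(\theta'))$. Transferring to $F$, we see from the definition of $\beta$ that the sum in the statement equals $\lambda(\Tr_{L/F}\{x,y'\})$.
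\end{proof}

Fix $\theta$. For a character $\psi \colon (\Z/N\Z)^\times \to \overline{\F}_p^\times$, set
$$
\eta_{a,\psi} = \sum_{t \in (\Z/N\Z)^\times} \eta_a(\theta^t) \otimes \psi(t) \in \mc{E} \otimes \overline{\F}_p.
$$

\begin{lemma} \label{units}
For $N$ sufficiently large, there exists $\psi$ such that $\eta_{3,\psi}$ and $\eta_{k-3,\psi^{-1}}$ are both nonzero.
\end{lemma}

\begin{proof}
Let $\psi$ be even and primitive, and let $a \in \{3,k-3\}$. Then $\chi = \psi^{-1}\omega^{1-a}$ is even of conductor $Np$. As $p \nmid [F_N:\Q]$, the $\chi$-eigenspace of $\mc{E} \otimes \overline{\F}_p$ is a line. Since $\chi$ is primitive, the image of the cyclotomic units in this line is spanned by $\eta_{a,\psi}$. By Sinnott's formula \cite{sinnott}, the index of the cyclotomic units in $\mc{E}$ is the class number of the real subfield of $F_N$, up to a power of $2$. By Washington's theorem \cite{wa-nonp}, the $p$-part of this class number is bounded as $N$ runs over the powers of $3$. Hence the number of $\psi$ with $\eta_{a,\psi} = 0$ is bounded, while the number of even primitive $\psi$ is not.
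\end{proof}

\begin{proof}[Proof of Theorem \ref{generation}]
Take $N$ and $\psi$ as in Lemma \ref{units}. Extend $\sigma_j$ to $F_N$ so that it fixes $\mu_N$. Replacing $\mf{q}$ by $\sigma_j\mf{q}$ multiplies $\ind_{\mf{q}}(\eta_a(\theta))$ by $j^{a-1}$ and $\lambda_{\mf{q}}$ by $j^{2-k}$, so it leaves the summand in Lemma \ref{classes} unchanged. That lemma therefore says, for each $\mf{q}$ and $\theta'$, that
$$
\lambda_{\mf{q}}\sum_{t \in (\Z/N\Z)^\times}\ind_{\mf{q}}(\eta_3(\theta^t))\,\ind_{\mf{q}}(\eta_{k-3}((\theta')^t)) = 0.
$$
Taking $\theta' = \theta^c$, multiplying by $\psi^{-1}(c)$, and summing over $c$, we find that
\begin{equation} \label{three}
\lambda_{\mf{q}} \cdot \ind_{\mf{q}}(\eta_{3,\psi}) \cdot \ind_{\mf{q}}(\eta_{k-3,\psi^{-1}}) = 0.
\end{equation}

Suppose that $\lambda \neq 0$. Let $G$ be the Galois group over $F_N$ of the compositum of $F_N(\mc{E}^{1/p})$ with the maximal unramified abelian extension of $F$ of exponent $p$. This is an $\fp$-vector space that surjects onto $A/p$. By class field theory and Kummer theory, each factor in \eqref{three} vanishes exactly when the Frobenius of $\mf{q}$ lies in a certain proper subspace of $G$. As $p > 2$, three proper subspaces do not cover $G$. This contradicts the Chebotarev density theorem.
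\end{proof}

\section{Double zeta values} \label{periods}

\subsection{Motives and their periods}

We use the category of mixed Tate motives over $\Z[\frac12]$ of Deligne and Goncharov \cite{dg}. In it, $\mr{Ext}^2$ vanishes, as does $\mr{Ext}^1(\Q,\Q(n))$ for even $n$. Let $\mc{A}$ be its graded Hopf algebra of framed objects, with coproduct
$$
\Delta[W,v,f] = \sum_j [W,e_j,f] \otimes [W,v,e_j^*]
$$
and reduced coproduct $\Delta'$. It has no nonzero primitive element of even weight. It contains the motivic iterated integrals on ${\bf P}^1 - \{0,\pm1,\infty\}$. In particular, it contains motivic versions $\Li^{\mc{M}}$ of the values at $\pm1$ of
$$
\Li_n(z) = \sum_{m>0}\frac{z^m}{m^n}, \qquad \Li_{r,s}(z) = \sum_{0<m<n}\frac{z^n}{m^rn^s}.
$$
Set $\xi_1 = \Li_1^{\mc{M}}(-1)$ and $\xi_n = \Li_n^{\mc{M}}(1)$ for $n \ge 2$. Then $\xi_n = 0$ for even $n$, and $\Li_n^{\mc{M}}(-1) = \epsilon_n\xi_n$. For odd $n \ge 3$, the class $\xi_n$ is an extension of $\Q$ by $\Q(n)$ defined over $\Z$. Its $p$-adic realization is $\pm x_n$, with a sign independent of $n$ (see \cite{deligne} and \cite[Corollary 9.7]{hw}). Inverting the sequence $(1-\zeta_{p^j})$ if necessary, we take the sign to be $+$.

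The $p$-adic realization $V$ of any of these motives is crystalline at $p$. Write $D(V) = D_{\mr{cris}}(V)$. Its Hodge filtration splits its weight filtration, so $D(V)$ is graded, and the Frobenius $\varphi$ acts as $p^{-n}$ on the canonical generator $e_n$ of $D(\qp(n))$. Define $\per[W,v,f] = f(\tilde v)$, where $\tilde v$ is the $\varphi$-fixed vector with leading term $v$. By the comparison theorem for fundamental groups, $\per$ takes motivic iterated integrals to Coleman's iterated integrals (see \cite{besser}, \cite{olsson}, and \cite{cu}).

For odd $a \ge 3$ and odd $b \ge 1$, there is a unique $\xi_{a,b} \in \mc{A}$ of weight $k = a+b$ with $\Delta'\xi_{a,b} = \xi_a \otimes \xi_b$. It is the extension of $\Q$ by the $b$th twist of the extension $\xi_a$ that lifts $\xi_b$. We set
\begin{equation} \label{zdef}
z(a,b) = (1-p^{-k})\per(\xi_{a,b}) - p^{-b}\zeta_p(a)\per(\xi_b).
\end{equation}

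\begin{lemma} \label{coproduct}
Let $r \ge 1$ and $s \ge 3$ be odd, and let $k = r+s$. Then
$$
\Li_{r,s}^{\mc{M}}(-1) = \sum_{\substack{3 \le a < k \\ a \text{ odd}}} M_{s,a}\,\xi_{a,k-a}.
$$
\end{lemma}

\begin{proof}
It suffices to compare reduced coproducts. The left-hand side is the iterated integral $I(0;1\,0^{r-1}1\,0^{s-1};-1)$. By \cite[Theorem 1.2]{goncharov}, its coproduct is a sum over subwords, in which the right factor is the integral of the subword and the left factor is the product of the integrals of the deleted strings. A nonempty string of zeros has integral zero, as $\log(\pm1) = 0$ in $\mc{A}$. So, in the reduced coproduct, we delete one string containing one letter $1$. If it has length $a$, then the right factor is $-\Li_{k-a}^{\mc{M}}(-1)$, and we may assume that $a$ is odd.

For $x, y \in \{0,\pm1\}$, the deleted string has integral
$$
I(x;0^c\,1\,0^{a-1-c};y) = (-1)^c\binom{a-1}{c}\bigl(\Li_a^{\mc{M}}(x) - \Li_a^{\mc{M}}(y)\bigr),
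$$
where $\Li_a^{\mc{M}}(0) = \Li_1^{\mc{M}}(1) = 0$. A string containing the first $1$ contributes only if $a = r$, and then it gives $-\Li_a^{\mc{M}}(1)$. The strings containing the second $1$ give $\binom{a-1}{r-1}\Li_a^{\mc{M}}(1)$ from the endpoint $x = 1$ and $-\binom{a-1}{s-1}\Li_a^{\mc{M}}(-1)$ from the endpoint $y = -1$. These all vanish for $a = 1$, and for $a \ge 3$ the total is $M_{s,a}\,\xi_a \otimes \xi_{k-a}$.
\end{proof}

\subsection{The action of Frobenius}

For continuous $f \colon \zp \to \qp$, we have
\begin{equation} \label{limit}
\sum_{n \ge 0} f(n)z^n = \lim_{j \to \infty}\frac{1}{1-z^{p^j}}\sum_{0 \le n < p^j} f(n)z^n.
\end{equation}
The right-hand side continues the series analytically to the complement of the residue disc of $1$ in the closed unit disc. The function $\binom{n}{j}$ gives the series $z^j/(1-z)^{j+1}$. If $f$ is locally analytic, then its Mahler coefficients decay exponentially, so the continuation is overconvergent: it extends to the region $|z-1| > c$ of ${\bf P}^1$ for some $c < 1$. The same holds for $\sum f(m,n)z^{m+n}$ if $f$ is locally analytic on $\zp^2$.

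Let $\ell_a(z)$ and $\ell_{r,s}(z)$ be the series for $\Li_a$ and $\Li_{r,s}$ with all indices prime to $p$. They are overconvergent, since $n \mapsto \sum_{0<m<n,\,p \nmid m}m^{-r}$ extends to a locally analytic function on $\zp$. By \eqref{limit}, the limit defining $H(r,s)$ exists and equals $\ell_{r,s}(-1)$. Coleman's formula \cite{coleman} states that
\begin{equation} \label{colemanformula}
(1-p^{-a})\Li_a(-1) = \ell_a(-1) = \epsilon_a\zeta_p(a) \qquad (a \ge 2).
\end{equation}
In particular, $(1-p^{-a})\per(\xi_a) = \zeta_p(a)$.

\begin{proposition} \label{explicit}
We have $z(a,b) = Z(a,b)$ for all odd $a \ge 3$ and odd $b \ge 1$.
\end{proposition}

\begin{proof}
Let $r$, $s$, and $k$ be as in Lemma \ref{coproduct}. We claim that
\begin{multline*}
\Li_{r,s}(z) - p^{-k}\Li_{r,s}(z^p) = \ell_{r,s}(z) + \sum_{a \ge s}\binom{-s}{a-s}\ell_a(z)\,p^{a-k}\Li_{k-a}(z^p) \\
- \sum_{a > r}\binom{-r}{a-r}\zeta_p(a)\,p^{a-k}\Li_{k-a}(z^p).
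\end{multline*}
For $|z| < 1$, the left-hand side is the sum over the pairs $m < n$ not both divisible by $p$. Those with $p \nmid mn$ give the first term. Those with $p \mid m$ give the second, on writing $n = m+t$ and expanding $(t+m)^{-s}$ in powers of $m$. Those with $p \mid n$ give the third, by Washington's formula \cite{wa-sums}
$$
\sum_{\substack{0<m<n \\ p \nmid m}} m^{-r} = -\sum_{j \ge 1}\binom{-r}{j}\zeta_p(r+j)n^j \qquad (p \mid n).
$$
In each of the two sums, the terms with $a \ge k$ add up to an overconvergent function, by the discussion above. So, both sides are Coleman functions. By the uniqueness principle for such functions \cite{coleman, besser}, the claim holds at $z = -1$.

At that point, the terms with even $a$ vanish by \eqref{colemanformula}, and we obtain
$$
(1-p^{-k})\Li_{r,s}(-1) = H(r,s) + \sum_{\substack{a \ge 3 \\ a \text{ odd}}} M_{s,a}\,\zeta_p(a)\,p^{a-k}\,\frac{\Li_{k-a}(-1)}{\epsilon_{k-a}}.
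$$
The last fraction is $\per(\xi_{k-a})$ for $a < k$ and $\zeta(k-a)$ for $a > k$. By Lemma \ref{coproduct} and \eqref{zdef}, the $z(a,k-a)$ therefore satisfy \eqref{system}.
\end{proof}

\section{Comparison with Galois cohomology} \label{comparison}

\subsection{Interpolation} \label{interpolation}

Let $V$ be a crystalline representation of $G_{\qp}$ that is an iterated extension of representations $\qp(n)$ with $n \ge 2$. Any $x \in H^1(\qp,V)$ is the class of a crystalline extension $W$ of $\qp$ by $V$. Let $e_0$ be the lift of $1$ to $\mr{Fil}^0D(W)$, and set $\delta(x) = (\varphi-1)e_0$. This defines an isomorphism $\delta \colon H^1(\qp,V) \to D(V)$. Up to a universal sign, it is the Bloch-Kato logarithm followed by $1-\varphi$.

Let $a, b \ge 3$ be odd with $a \le i-3$, let $k = a+b$, and let $V_a = E_a \otimes \qp$. The realization $x_{a,b} \in H^1(G_S,V_a(b))$ of $\xi_{a,b}$ lifts $x_b$. By \eqref{colemanformula}, we have $\delta(x_n) = \zeta_p(n)e_n$. In the graded basis of the extension $x_{a,b}$, it follows that
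\begin{equation} \label{frobenius}
\varphi e_0 = e_0 + \zeta_p(b)e_b + ze_k, \qquad \varphi e_b = p^{-b}(e_b + \zeta_p(a)e_k), \qquad \varphi e_k = p^{-k}e_k
\end{equation}
for some $z \in \qp$. The vector $e_0 + \per(\xi_b)e_b + \per(\xi_{a,b})e_k$ is fixed by $\varphi$. Comparing coefficients of $e_k$, we see that $z = z(a,b)$. Thus, Proposition \ref{explicit} gives
\begin{equation} \label{delta}
\delta(x_{a,b}) = \zeta_p(b)e_b + Z(a,b)e_k.
\end{equation}

We now apply Perrin-Riou's regulator and its explicit reciprocity law (see \cite{pr} and \cite[Theorem B.5]{lz}), in the following form. Let $V$ be $\qp$ or $V_a$, and let $\mb{x}$ be a class in the Iwasawa cohomology of $V$ over $\qp(\mu_{p^\infty})$, with specializations $\mb{x}_m \in H^1(\qp,V(m))$. As $m \ge 2$ runs over a residue class modulo $p-1$ other than $0$ and $1$, the vectors
\begin{equation} \label{regulator}
\frac{1}{(m-1)!}(1-p^{-1}\varphi^{-1})^{-1}\delta(\mb{x}_m) \in D(V(m)) \cong D(V)
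\end{equation}
are the values at $t_m$ of an element of $\mc{H} \otimes D(V)$. Here, $\varphi$ is the Frobenius of $D(V(m))$. (The usual hypothesis that $V$ have no trivial quotient is not needed on these components. One may apply the theorem to $V(1)$ and divide by the logarithm, since the dual exponential maps for $V(1)$ are zero.) For $V = \qp$, this construction is Coleman's isomorphism of the local Iwasawa cohomology with $\Lambda$, by \cite[Theorem 2.1]{bk}. We may therefore normalize $\tau$ so that
\begin{equation} \label{normalization}
\delta(\mb{e}_k) = (k-1)!\,(1-p^{k-1})\,e_k
\end{equation}
for all positive $k \equiv i \bmod p-1$.

\begin{proof}[Proof of Theorem \ref{main}]
Let $\pi$ be the linear form on $D(V_a)$ that is $1$ on $e_a$ and kills the $\varphi$-fixed vector $e_0 + \per(\xi_a)e_a$. Viewed on $D(V_a(b))$, it satisfies
$$
\pi(e_k) = 1, \qquad \pi(e_b) = \frac{p^a}{1-p^a}\zeta_p(a), \qquad \pi \circ \varphi = p^{-k}\pi.
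$$
Applying $\pi$ to \eqref{regulator} and shifting the variable by $a$, we obtain a map $\mc{L} \colon H^1(\qp,\mb{E}_a) \to \mc{H}$ with
$$
\mc{L}(\mb{x})(t_k) = \frac{\pi\delta(\mb{x}(t_k))}{(b-1)!\,(1-p^{k-1})}
$$
for $k$ and $b$ as in the theorem, where $\mb{x}(t_k) \in H^1(\qp,E_a(b))$ is the specialization. An element of $\mc{H}$ is determined by its values at these $t_k$. This shows that $\mc{L}$ is $\Lambda$-linear, and it proves the uniqueness of $\mc{Z}_a$.

Set $\mc{Z}_a = \mc{L}(\loc\mb{z}_a)/g$. The class $\mb{z}_a(t_k)$ lifts $g(t_k)c_b$, and $g(t_k) \neq 0$. Since $H^1(G_S,\qp(k)) = 0$, such a lift is unique, so
\begin{equation} \label{specialize}
\mb{z}_a(t_k) = g(t_k)\,(b-1)!\,(1-p^{b-1})\,x_{a,b}.
\end{equation}
Part a now follows from \eqref{delta}.

By \eqref{normalization}, we have $\mc{L}(\mb{e})(t_k) = (k-1)!/(b-1)!$, which means that $\mc{L}(\mb{e}) = \mf{l}_a$. Hence \eqref{localglobal} gives
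$$
\frac{\mc{Z}_a}{\mf{l}_a} = \frac{\mc{L}(\mb{w}_a)}{\mf{l}_a} + \frac{h'_a}{g}.
$$
The first term on the right is regular at the zeros of $g$. Therefore $h_a = h'_a$, and part b is Corollary \ref{fitt2}.
\end{proof}

\begin{remark}
Up to a unit, $x_a \cup \mb{c}_a$ is obtained from the value $\Psi_K(1-\zeta)$ of the reciprocity map of \cite{sh} by applying the $a$th Soul\'e character to its second factor. Wherever Sharifi's conjecture holds, the principal parts of the $\mc{Z}_a$ are thus images of values of the two-variable $p$-adic $L$-function modulo the Eisenstein ideal. We have not used the conjecture.
\end{remark}

\subsection{Small weights}

\begin{proof}[Proof of Theorem \ref{vandiver}]
Take $i = k$ and $b = k-a$. Then $\zeta_p(a), \zeta_p(b) \in \zp$, and \eqref{normalization} shows that $\delta$ identifies $H^1(\qp,\zp(k))$ with $\zp e_k$.

Consider the filtered module given by \eqref{frobenius} with $z = 0$. The lattice spanned by $e_0$, $e_b$, and $e_k$ is strongly divisible, and its filtration has length $k \le p-3$. By Fontaine-Laffaille theory (see \cite{fl} and \cite[Section 4]{bk}), it defines a $G_{\qp}$-lattice that is an extension of $\zp$ by an extension of $\zp(b)$ by $\zp(k)$. The latter extension agrees with $E_a(b)$ rationally, and hence integrally, since $H^1(\qp,\zp(a))$ is torsion-free. We obtain a lift of $\loc x_b$ to $H^1(\qp,E_a(b))$ on which $\delta$ takes the value $\zeta_p(b)e_b$. Any other integral lift differs from it by an element of $H^1(\qp,\zp(k))$. In particular, the coefficient of $e_k$ in $\delta(\mb{w}_a(t_k))$ lies in $\zp$.

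Now specialize \eqref{localglobal} at $t_k$ and apply $\delta$. By \eqref{delta}, \eqref{normalization}, and \eqref{specialize}, the number $g(t_k)Z(a,b)$ is congruent to a unit multiple of $h_a(t_k)$ modulo $g(t_k)\zp$. Since $g(t_k)$ is a unit multiple of $B_k$, the formula for the order follows from Theorem \ref{main}. By Nakayama's lemma, $X^{(k)}/(T-t_k)X^{(k)}$ and $A^{(k)}$ vanish together.
\end{proof}

\begin{proof}[Proof of Corollary \ref{elementary}]
We first check that the right-hand side of \eqref{system} is congruent to $H_s/2$ modulo $p$. As $0 < r < p-1$, the sum $\sum_{0<m<n,\,p \nmid m}m^{-r}$ modulo $p$ depends only on $n$ modulo $p$, so $H(r,s) \equiv H_s/2$. For $a > k$, the number $\zeta_p(a)$ is integral unless $p-1$ divides $a-1$, in which case $a-k \ge 2+v_p(a-1)$. So, every term of the series is divisible by $p$.

If $A^{(k)} \neq 0$, then Theorem \ref{vandiver} gives $Z(a,k-a) \in \zp$ for $a \le k-3$. As $M_{k-1,k-1} = 2^{2-k}-2$ is a unit, the equation for $s = k-1$ shows that $Z(k-1,1) \in \zp$ as well. Hence $(H_s)$ lies in the column span of $M$ modulo $p$. Conversely, if $p^2 \nmid \det M$, then $p$ kills the cokernel of $M$ over $\zp$. Solvability of \eqref{system} modulo $p$ then forces its unique solution to be integral, so $A^{(k)} \neq 0$.
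\end{proof}

It remains to justify the statements of Section \ref{special}. For $k = 12$, scaling the columns of $M$ by $691$-adic units gives
$$
\left(\begin{matrix}
3 & 90 & 945 & 7140 & 45 \\
0 & 15 & 945 & 25018 & 210 \\
0 & 0 & 1023 & 25060 & 210 \\
0 & 96 & 960 & 7423 & 45 \\
4 & 16 & 64 & 256 & 1
\end{matrix}\right).
$$
Modulo $691$, this matrix has rank $4$, and its left kernel is spanned by $(4,331,486,53,-3)$. We also have
$$
M \cdot \left(1,-3,3,-1,\tfrac{108}{2047}\right)^t = -\tfrac{3 \cdot 691}{1024}\,(0,28,25,1,0)^t.
$$
The product of $(4,331,486,53,-3)$ with $(0,28,25,1,0)^t$ is $50$ modulo $691$, so $691$ exactly divides $\det M$. Corollary \ref{elementary} now gives the criterion \eqref{example}. Finally, the vector with entries $691\,Z(a,12-a)$ is integral and reduces into the right kernel of $M$. By Theorem \ref{vandiver}, its reduction is nonzero exactly when $A^{(12)} = 0$.

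\end{document}
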